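\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal{L}}
\title{On the Sum of the Cube of a Prime\\ and a Square-free Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every sufficiently large integer is the sum of the cube of a prime and a square-free number. The corresponding theorems for primes and for squares of primes date from 1931 and 1935.

First, we bound the number of integers $x$ for which $N-x^d$ has a very large $(d-1)$th power as a divisor, uniformly in $N$. We then deduce an asymptotic formula for the number of ways of writing $N$ as the $d$th power of a prime plus a $(d-1)$-free number, for every odd $d\geq 3$. Finally, we use character sums to obtain the same formula for every even $d \geq 4$. All of the results are unconditional.
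\end{abstract}

\section{Introduction}

\begin{quote}
\textit{``Can you do Addition?'' the White Queen asked.}
\flushright -- Lewis Carroll, \textit{Through the Looking-Glass}
\end{quote}

A positive integer is called $k$-free if no $k$th power of a prime divides it. This paper asks which integers are the sum of a given power of a prime and a $k$-free number. We begin with the history of the question, and then state our results.

\subsection{A short history of the problem}

In 1931, Estermann \cite{estermann} proved that all large integers are of the form $p+m$, with $p$ prime and $m$ square-free. Four years later, Erd\H{o}s \cite{erdos35} did the same for $p^2+m$, provided that the integer is not $1$ modulo $4$. These two theorems have since been made completely explicit by Dudek \cite{dudek} and by Dudek and Platt \cite{dudekplatt}. Erd\H{o}s remarked that his method also handles the sum of $p^d$ and a $d$-free number; see also Rao \cite{rao}. For cubes, this gives a summand that is only cube-free.

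The step from $d$-free to $(d-1)$-free numbers is well understood for a \emph{fixed} irreducible polynomial $f$ of degree $d\geq3$. Under the natural local conditions, Erd\H{o}s \cite{erdos53} showed in 1953 that $f(n)$ is $(d-1)$-free infinitely often, and Hooley \cite{hooley67} supplied the asymptotic formula. Erd\H{o}s asked for the same with $n$ prime. This was proved by Hooley \cite{hooley77} for large $d$, by Nair \cite{nair} for $d\geq7$, by Browning \cite{browning} for $d\geq5$, by Heath-Brown \cite{hb13} for $f(x)=x^d+c$, by Helfgott \cite{helfgott} for $d=3$, and by Reuss \cite{reuss} in general. A recent preprint \cite{openai} reaches $(d-2)$-free values at integer arguments for all $d\geq4$, again with $f$ fixed.

The additive problem concerns the polynomial $N-x^d$, and the results just listed do not apply to it, since the polynomial changes with $N$. The arguments of \cite{helfgott,reuss,openai} carry constants that depend on the arithmetic of the field generated by a root of $f$. Here that field is $\mathbb{Q}(N^{1/d})$, whose discriminant may be far larger than the number of available primes. The argument of \cite{hb13} needs $c$ to be small compared with $x^d$. Results that allow the coefficients to grow, such as those of Browning and Shparlinski \cite{bs}, average over the polynomial.

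\subsection{Summary of results}

Our main result is the following.

\begin{theorem}\label{cubes}
Every sufficiently large integer is the sum of the cube of a prime and a square-free number.
\end{theorem}

This is a consequence of a more general theorem. Fix $d\geq3$ and put $k=d-1$. Let $R(N)$ be the number of primes $p<N^{1/d}$ for which $N-p^d$ is $k$-free. Let $\rho(n)$ be the number of reduced classes $x$ modulo $n$ with $x^d\equiv N \pmod n$, and set
$$\mathfrak{S}(N)=\prod_{\ell}\bigg(1-\frac{\rho(\ell^k)}{\varphi(\ell^k)}\bigg),$$
where $\ell$ runs over the primes.

\begin{theorem}\label{main}
For each $d\geq3$ there exists $c>0$ such that
$$R(N)=\mathfrak{S}(N)\,\pi(N^{1/d})+O\bigg(\frac{N^{1/d}}{(\log N)^{1+c}}\bigg).$$
If $d$ is odd, any $c<1/\varphi(d)$ is admissible. Moreover, $\mathfrak{S}(N)\gg1$ unless $d=4$ and $N\equiv1\pmod 8$. Apart from this exception, therefore, every sufficiently large $N$ is the sum of the $d$th power of a prime and a $(d-1)$-free number.
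\end{theorem}

The exception is a real one. If $N\equiv1\pmod 8$ and $N\equiv16\pmod{27}$, then $N-p^4$ is never cube-free.

We know of no earlier proof of Theorem \ref{cubes}, or of the case $d=4$ of Theorem \ref{main}, and these are the cases of chief interest. Write $X=N^{1/d}$. The difficulty lies with the solutions of
\begin{equation}\label{surface}
N-x^d=aq^k
\end{equation}
in which $x$, $a$ and $q$ are all about $X$ in size. Counting by the prime $q$ gives $O(\pi(X))$ solutions, which is as large as the main term. The determinant method in the form due to Salberger \cite{salberger} gives a bound of roughly $X^{2/\sqrt d}$. For $d\geq5$ one would thus expect Browning's argument to adapt to the additive problem, but for $d=3$ and $d=4$ nothing is saved.

Our proof runs as follows. Suppose that $a$ has a small factor, say $a=mb$ with $b$ somewhat less than $X$. Then $x$ is a root of $N-x^d$ modulo $b$, and there are comparatively few such pairs of modulus and root. If (\ref{surface}) has many solutions, they must therefore fall into large groups that share both. Any $K$ members of a group give a single integer point on a new surface, whose degree grows exponentially with $K$. On that surface a crude form of the determinant method is enough. It then remains to deal with those $a$ that have no suitable factor.

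Counting by the cofactor $a$ goes back to Erd\H{o}s and Hooley \cite{erdos53,hooley67}, and the determinant method we use is that of Heath-Brown \cite{hb02}. Passing to a fibre power to gain uniformity is familiar from the work of Caporaso, Harris and Mazur \cite{chm}. The new step is to form such a fibre power from the small divisors of $a$.

Section 2 carries out this step. Section 3 proves Theorem \ref{main} for odd $d$, and so Theorem \ref{cubes}. Section 4 treats even $d$. Throughout, we write
$$f(x)=N-x^d,\qquad X=N^{1/d},\qquad \LL=\log X,$$
and we assume that $N$ is large in terms of $d$. Implied constants may depend on $d$, $c$ and $\epsilon$, and on nothing else unless we say so. The letters $p$, $\ell$ and $r$ denote primes, and $\omega(n)$ is the number of distinct prime factors of $n$.

\section{Values that share a divisor}

We will need the following theorem of Bombieri and Pila \cite[Theorem 5]{bp}.

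\begin{lemma}\label{bp}
Let $G$ be an irreducible polynomial in two variables over $\mathbb{C}$, of degree $D\geq2$. Then $G$ has $O_{D,\epsilon}(T^{1/2+\epsilon})$ integer zeroes in $[1,T]^2$, uniformly in its coefficients.
\end{lemma}

Their theorem is stated for real coefficients. If $G$ is not proportional to a real polynomial, then its integer zeroes are also zeroes of $\overline{G}$, and there are at most $D^2$ of them by B\'ezout's theorem.

We fix an even integer $K=K(d)$ with
\begin{equation}\label{K}
h:=2^{K/2}-1\geq 40(dK+1).
\end{equation}
For example, $K=24$ will do when $d=3$. The next lemma counts the points on the surface described in the introduction.

\begin{lemma}\label{fibre}
Let $t_1=0,t_2,\ldots,t_K$ be distinct integers and let $m_1,\ldots,m_K$ be positive integers. Let $\mathcal{S}$ be the set of pairs of positive integers $(b,x)$ for which there are positive integers $q_1,\ldots,q_K$ with
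$$1\leq x+t_ib\leq X\quad\text{and}\quad f(x+t_ib)=m_i\,b\,q_i^k\qquad(1\leq i\leq K).$$
Then $\#\mathcal{S}\ll X^{7/8}$, uniformly in the $t_i$ and $m_i$.
\end{lemma}

\begin{proof}
Note that $b,x\leq X$ on $\mathcal{S}$. To each point of $\mathcal{S}$ we attach the integers $z_i=m_ibq_i$. These satisfy $1\leq z_i\leq X^d$ and
$$z_i^k=F_i(b,x),\qquad\text{where}\quad F_i(b,x)=(m_ib)^{k-1}f(x+t_ib).$$
We will divide $\mathcal{S}$ into $O(X^{1/10})$ classes, show that each class lies on a plane curve of bounded degree, and count the points on these curves.

\emph{The classes.} Take the $20dK$ smallest primes exceeding $X^{1/20}$. They are larger than $k$, and they are $O(X^{1/20})$ by Bertrand's postulate. Their product exceeds $X^{dK}$. For each point of $\mathcal{S}$ we can therefore choose one of them, say $r$, that does not divide $z_1\cdots z_K$. We put two points in the same class if they have the same $r$ and the same residues of $b,x,z_1,\ldots,z_K$ modulo $r$. Each $r$ gives at most $k^Kr^2$ classes, so there are $O(X^{1/10})$ in all.

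\emph{A relation on each class.} Fix a class, and a point $(b_0,x_0)$ in it with attached integers $z_{0,i}$. As $z_{0,i}$ is an $r$-adic unit, we may write
$$F_i(b_0+u,x_0+v)=z_{0,i}^k\big(1+E_i(u,v)\big),$$
where $E_i\in\mathbb{Z}_r[u,v]$ has no constant term. Since $r\nmid k$, the power series
$$\Phi_i(u,v)=z_{0,i}\sum_{n\geq0}\binom{1/k}{n}E_i(u,v)^n$$
has coefficients in $\mathbb{Z}_r$. At any point of the class, both $z_i$ and $\Phi_i(b-b_0,x-x_0)$ are $k$th roots of $F_i(b,x)$ that are congruent to $z_{0,i}$ modulo $r$. They are equal by Hensel's lemma.

Put $J=2^K$, and consider the $J$ products $z_I=\prod_{i\in I}z_i$ with $I\subseteq\{1,\ldots,K\}$. Modulo $r^h$, each $z_I$ is a linear combination of the monomials
$$(b-b_0)^{e}(x-x_0)^{e'},\qquad e+e'<h,$$
with coefficients that depend only on $I$ and the class. The number of these monomials is $h(h+1)/2<J/2$.

Now take any $J$ points of the class and form the $J\times J$ matrix of their products $z_I$. It has the shape $A+r^hB$, where $A$ and $B$ have entries in $\mathbb{Z}_r$ and $A$ has rank less than $J/2$. We expand the determinant by columns. Any term that takes at least $J/2$ columns from $A$ vanishes, so the determinant is divisible by $r^{hJ/2}$. By (\ref{K}),
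$$r^{hJ/2}>X^{hJ/40}\geq X^{(dK+1)J}\geq J!\,X^{dKJ},$$
and the last quantity bounds the absolute value of the determinant. The determinant is therefore zero.

It follows that the vectors $(z_I)_I$ coming from the class span a proper subspace of $\mathbb{Q}^J$. In other words, there is a nonzero polynomial $\Lambda(Z_1,\ldots,Z_K)$, of degree at most one in each variable, with $\Lambda(z_1,\ldots,z_K)=0$ throughout the class.

\emph{A curve for each class.} Consider the product
$$\prod_{\zeta_1,\ldots,\zeta_K}\Lambda(\zeta_1Z_1,\ldots,\zeta_KZ_K),$$
where each $\zeta_i$ runs over the $k$th roots of unity. This is a polynomial in $Z_1^k,\ldots,Z_K^k$. Replacing each $Z_i^k$ by $F_i(b,x)$, we obtain a polynomial $G(b,x)$ of degree $O(1)$ that vanishes on the class.

We claim that $G$ is not the zero polynomial. In $\mathbb{C}[b,x]$, the factor $x+t_ib-X$ divides $F_i$ exactly once. It divides no other $F_j$, because the $t_j$ are distinct. Hence $\prod F_i^{e_i}$ is a $k$th power in $\mathbb{C}(b,x)$ only when $k$ divides every $e_i$. Let $y_i$ be a $k$th root of $F_i$. By Kummer theory, the monomials $\prod y_i^{e_i}$ with $0\leq e_i<k$ are linearly independent over $\mathbb{C}(b,x)$. Since $k\geq2$, none of the factors $\Lambda(\zeta_1y_1,\ldots,\zeta_Ky_K)$ of $G$ is zero, and the claim follows.

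\emph{Points on the curve.} By Lemma \ref{bp}, the irreducible factors of $G$ of degree at least two account for $O(X^{1/2+\epsilon})$ points. There remain $O(1)$ lines.

Take a line that contains a point of $\mathcal{S}$, and let $\sigma$ be one of the coordinates $b,x$ that is not constant on it. The line is then given by $b=\beta(\sigma)$ and $x=\alpha(\sigma)$, where $\alpha$ and $\beta$ have degree at most one and $\beta \neq 0$. Each point of $\mathcal{S}$ on the line gives a zero $(\sigma,q_1)$ of
$$G_1(\sigma,q)=m_1\beta(\sigma)q^k-f(\alpha(\sigma)),$$
with $1\leq\sigma\leq X$ and $1\leq q_1\leq N^{1/k}\leq X^{3/2}$. A factor of $G_1$ of the form $\sigma-\sigma_0$ accounts for at most one point of the line. Any other linear factor would give an identity
$$m_1\beta(\sigma)\lambda(\sigma)^k=f(\alpha(\sigma)),$$
with $\lambda$ of degree at most one. If $\alpha$ is not constant, the right side has exactly $d\geq3$ distinct zeroes, whereas the left side has at most two or vanishes identically. If $\alpha$ is constant, the right side is a nonzero constant, whereas $\beta$ has a zero. So there is no such factor, and Lemma \ref{bp} shows that the line contains $O(X^{3/4+\epsilon})$ points of $\mathcal{S}$.

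Summing over the classes gives $\#\mathcal{S}\ll X^{1/10+3/4+\epsilon}$, and we take $\epsilon=1/40$.
\end{proof}

For the rest of the paper we set
$$\eta=\frac{1}{80K},\qquad M=X^{\eta}.$$
We can now prove our main tool. Its point is that the factor $m$ below may take $M$ different values at essentially no cost.

\begin{proposition}\label{tool}
Let $\mathcal{B}$ be any set of positive integers not exceeding $N$. Consider the positive integers $x<X$, coprime to $N$, such that
$$f(x)=m\,b\,q^k$$
for some positive integers $m\leq M$, $b\in\mathcal{B}$ and $q$. The number of these is
$$\ll\sum_{b\in\mathcal{B}}d^{\,\omega(b)}+X^{1-\eta/2}.$$
\end{proposition}

\begin{proof}
Choose one triple $(m,b,q)$ for each $x$. Since $x$ is coprime to $N$, so is $b$. The number of solutions of $x^d\equiv N\pmod b$ is then at most the number of $d$th roots of unity modulo $b$, which is at most $2d^{\,\omega(b)}$.

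For each $b$, cover $[1,X]$ by at most $1+X/(bM)$ disjoint half-open intervals of length $bM$. We sort the integers $x$ into groups according to the value of $b$, the class of $x$ modulo $b$, and the interval containing $x$. Since $\sum_{b\leq N}d^{\,\omega(b)}/b\ll\LL^d$, the number of groups is
\begin{equation}\label{groups}
\ll\sum_{b\in\mathcal{B}}d^{\,\omega(b)}\Big(1+\frac{X}{bM}\Big)\ll\sum_{b\in\mathcal{B}}d^{\,\omega(b)}+X^{1-\eta}\LL^d.
\end{equation}

Split each group into blocks of $K$ elements, leaving fewer than $K$ over. The number of leftover integers is bounded by a constant times (\ref{groups}), so we need only count the blocks.

Let $x_1<\cdots<x_K$ be a block, with factors $m_1,\ldots,m_K$. The numbers $t_i=(x_i-x_1)/b$ are distinct integers in $[0,M)$, with $t_1=0$. There are $O(M^{2K})$ choices for the $t_i$ and $m_i$. Once these are chosen, the block is determined by the pair $(b,x_1)$, which lies in the set $\mathcal{S}$ of Lemma \ref{fibre}. The number of blocks is therefore $O(M^{2K}X^{7/8})=O(X^{9/10})$, which is acceptable.
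\end{proof}

\section{Cubes and other odd powers}

We reduce the problem for all $d\geq3$ together, and assume that $d$ is odd only in the last step.

\subsection{The singular series}

If $\ell\mid N$ then $\rho(\ell^k)=0$. Otherwise, $\rho(\ell^k)$ is either zero or the size of the kernel of $x\mapsto x^d$ on $(\mathbb{Z}/\ell^k\mathbb{Z})^*$. In particular, $\rho(\ell^k)\leq2d$. Furthermore, the factor of $\mathfrak{S}(N)$ at $\ell$ is at least $1/2$ unless the exponent of this group divides $d$.

For odd $\ell$, the exponent is at least $2\cdot3^{d-2}>d$. For $\ell=2$, it is $2$ when $d=3$ and $2^{d-3}$ when $d\geq4$, so it divides $d$ only when $d=4$. In that case the factor is $0$ if $N\equiv1\pmod8$ and $1$ otherwise. As every factor is $1+O(\ell^{-2})$, this proves the assertion about $\mathfrak{S}(N)$ in Theorem \ref{main}.

\subsection{Removing the smaller primes}

Let $\mathcal{P}$ be the set of primes $p<X$ that do not divide $N$; this omits only $O(\LL)$ primes. We must discard those $p\in\mathcal{P}$ for which $\ell^k\mid f(p)$ for some $\ell$. As in \cite{dudekplatt} and \cite[\S2]{helfgott}, we divide the range of $\ell$ into parts. Let $\gamma\in(0,1]$ be a constant depending on $d$, to be chosen later.

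\begin{lemma}\label{small}
Let $\mathcal{E}$ be the set of $p\in\mathcal{P}$ such that $q^k\mid f(p)$ for some prime $q>X\LL^{-\gamma}$. Then
$$R(N)=\mathfrak{S}(N)\pi(X)+O\big(X\LL^{-1-\gamma}+\#\mathcal{E}\big).$$
\end{lemma}

\begin{proof}
Let $\xi=\LL/(6k)$ and let $P$ be the product of the primes up to $\xi$. Then $P^k\leq4^{k\xi}\leq X^{1/4}$. Write
$$\Delta(n)=\max_{(a,n)=1}\bigg|\pi(X;n,a)-\frac{\pi(X)}{\varphi(n)}\bigg|.$$
If $p\in\mathcal{P}$ then $p\nmid f(p)$. By inclusion--exclusion, the number of $p\in\mathcal{P}$ with $\ell^k\nmid f(p)$ for all $\ell\leq\xi$ is therefore
\begin{equation}\label{incl}
\pi(X)\prod_{\ell\leq\xi}\bigg(1-\frac{\rho(\ell^k)}{\varphi(\ell^k)}\bigg)+O\bigg(\sum_{e\mid P}\rho(e^k)\big(\Delta(e^k)+\LL\big)\bigg).
\end{equation}
The Bombieri--Vinogradov theorem \cite[Ch.\ 17]{ik} gives $\sum_{n\leq X^{1/4}}\Delta(n)\ll X\LL^{-4}$. We also have the trivial bound $\Delta(n)\ll X/\varphi(n)$ in this range. By the Cauchy--Schwarz inequality,
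$$\sum_{e\mid P}\rho(e^k)\Delta(e^k)\ll\bigg(X\sum_{e\mid P}\frac{\rho(e^k)^2}{\varphi(e^k)}\bigg)^{1/2}\big(X\LL^{-4}\big)^{1/2}\ll X\LL^{-2}.$$
The rest of the error in (\ref{incl}) is $O(X^{1/2})$, and the product is $\mathfrak{S}(N)+O(1/\xi)$. Thus (\ref{incl}) equals $\mathfrak{S}(N)\pi(X)+O(X\LL^{-2})$.

For $\xi<\ell\leq X^{1/(2k)}$ we use the Brun--Titchmarsh theorem \cite[Ch.\ 6]{ik}, in the form $\pi(X;n,a)\ll X/(\varphi(n)\LL)$ for $n\leq X^{1/2}$. The number of primes $p$ lost to this range is
$$\ll\sum_{\ell>\xi}\frac{X}{\ell^2\LL}\ll X\LL^{-2}.$$
For $X^{1/(2k)}<\ell\leq X\LL^{-\gamma}$ we count all the integers in the relevant classes. The number of primes lost here is
$$\ll\sum_{X^{1/(2k)}<\ell\leq X\LL^{-\gamma}}\Big(\frac{X}{\ell^k}+1\Big)\ll X\LL^{-1-\gamma}.$$
Any other prime that is lost belongs to $\mathcal{E}$.
\end{proof}

\subsection{Removing the larger primes}

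We now bring in Proposition \ref{tool}. Put $Y=\LL^{2d}$, and call a positive integer \emph{rough} if it has no prime factor up to $M$. Let $\mathcal{E}'$ be the set of $p\in\mathcal{P}$ with $p>M$ for which
\begin{equation}\label{shape}
f(p)=s\,b\,q^k,\qquad s\leq Y,\qquad b\leq X\LL^{k\gamma}/s,
\end{equation}
where $s$ is a positive integer, $b$ is rough, and $q>X\LL^{-\gamma}$ is prime.

\begin{lemma}\label{large}
We have
$$R(N)=\mathfrak{S}(N)\pi(X)+O\big(X\LL^{-1-\gamma}+\#\mathcal{E}'\big).$$
\end{lemma}

\begin{proof}
For each $p\in\mathcal{E}$, write $f(p)=aq^k$ with $q>X\LL^{-\gamma}$ prime. Then $a<X\LL^{k\gamma}$.

Suppose first that $a$ has a divisor $m$ with $Y<m\leq M$. Then $b=a/m$ is at most $X\LL^k/Y$. We apply Proposition \ref{tool} with $\mathcal{B}$ the set of all positive integers up to this bound. Since $\sum_{b\leq T}d^{\,\omega(b)}\ll T(\log T)^{d-1}$, the number of such $p$ is
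$$\ll\frac{X\LL^{2(d-1)}}{Y}+X^{1-\eta/2}\ll X\LL^{-2}.$$

Suppose instead that $a$ has no divisor in $(Y,M]$. Write $a=sb$, where $b$ is rough and all prime factors of $s$ are at most $M$. These prime factors are then at most $Y$. If $s>Y$, multiplying them together one at a time would produce a divisor of $a$ in $(Y,Y^2]$, which is impossible as $Y^2\leq M$. Hence $s\leq Y$, and so either $p\leq M$ or $p\in\mathcal{E}'$. The result now follows from Lemma \ref{small}.
\end{proof}

Now let $d$ be odd, and take $\gamma=1$. Let $\mathcal{Q}_0$ be the set of primes $\ell\nmid N$ with $Y<\ell\leq M$ and $\ell\equiv2\pmod d$. For these we have $(d,\ell-1)=1$, so $f$ has exactly one root modulo $\ell$, and this root is nonzero.

If $p\in\mathcal{E}'$, then (\ref{shape}) shows that no prime in $\mathcal{Q}_0$ divides $f(p)$. Thus $p$ avoids $\nu(\ell)$ given classes modulo each prime $\ell\leq M$, where $\nu(\ell)=2$ on $\mathcal{Q}_0$ and $\nu(\ell)=1$ otherwise. The standard upper bound sieve \cite[Theorem 2.2]{hr} gives
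$$\#\mathcal{E}'\ll X\prod_{\ell\leq M}\bigg(1-\frac{\nu(\ell)}{\ell}\bigg)\ll\frac{X}{\LL}\exp\bigg(-\sum_{\ell\in\mathcal{Q}_0}\frac1\ell\bigg).$$
The prime factors of $N$ above $Y$ have a reciprocal sum that is $O(\LL/Y)$. By Mertens' theorem for the class $2$ modulo $d$, we therefore have
$$\#\mathcal{E}'\ll\frac{X}{\LL}\bigg(\frac{\log Y}{\log M}\bigg)^{1/\varphi(d)}\ll\frac{X}{\LL}\bigg(\frac{\log\LL}{\LL}\bigg)^{1/\varphi(d)}.$$
Together with Lemma \ref{large}, this proves Theorem \ref{main} for odd $d$. The case $d=3$ gives Theorem \ref{cubes}.

\section{Even powers}

When $d$ is even, $f$ has a root modulo a prime $\ell \nmid N$ only if $N$ is a square modulo $\ell$. The primes up to $M$ may be too small for the classical estimates to supply many such $\ell$, so we estimate $\#\mathcal{E}'$ in another way.

Proposition \ref{tool} already bounds $\#\mathcal{E}'$ in terms of the number of rough $b$, and this falls short by only a small power of $\LL$. To recover that power we adapt an idea of Helfgott \cite{helfgott}. The values of $f$ are slightly biased with respect to characters of order $k$. The bias survives division by $q^k$, and few integers share it.

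Let $d\geq4$ be even, so that $k\geq3$ is odd. Put $w=\exp(\sqrt{\LL})$, and let $\mathcal{Q}$ be the set of primes $\ell\nmid N$ with
$$Y<\ell\leq w,\qquad\ell\equiv1\pmod k,\qquad\ell\equiv-1\pmod d.$$
The two congruences define one reduced class modulo $dk$. For each $\ell\in\mathcal{Q}$, choose a character $\chi_\ell$ modulo $\ell$ of order $k$, and define
$$c_\ell=\frac{1}{\ell-1}\sum_{x=1}^{\ell-1}\chi_\ell(f(x)),\qquad V=\sum_{\ell\in\mathcal{Q}}|c_\ell|^2.$$

\begin{lemma}\label{bias}
We have $|c_\ell|^2=\ell^{-1}+O(\ell^{-3/2})$ for $\ell\in\mathcal{Q}$, and
$$V=\bigg(\frac{1}{2\varphi(dk)}+o(1)\bigg)\log\LL.$$
\end{lemma}

\begin{proof}
Let $\lambda$ be the quadratic character modulo $\ell$. Since $(d,\ell-1)=2$, the congruence $x^d\equiv y \pmod \ell$ has $1+\lambda(y)$ solutions. Hence
$$\sum_{x\bmod\ell}\chi_\ell(N-x^d)=\lambda(N)\chi_\ell(N)\sum_{y\bmod\ell}\lambda(y)\chi_\ell(1-y).$$
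As $k$ is odd, none of $\lambda$, $\chi_\ell$ and $\lambda\chi_\ell$ is principal. The Jacobi sum on the right thus has absolute value $\sqrt\ell$, and the first statement follows on removing the term $x=0$. The second follows from Mertens' theorem modulo $dk$, the prime factors of $N$ again being negligible.
\end{proof}

Next we need a large deviation estimate for rough numbers. We deduce it from the large sieve of Bombieri and Davenport \cite[Th\'eor\`eme 8]{bombieri}. This states that if $(a_n)$ is supported on rough integers $n\leq T$, then
\begin{equation}\label{ls}
\sum_{t\leq M}\log\frac{M}{t}\sum_{\substack{\psi\bmod t\\ \psi\text{ primitive}}}\bigg|\sum_na_n\psi(n)\bigg|^2\ll(T+M^2)\sum_n|a_n|^2.
\end{equation}

\begin{lemma}\label{deviation}
For each $\ell\in\mathcal{Q}$, let $g_\ell:(\mathbb{Z}/\ell\mathbb{Z})^*\to[-1,1]$ have mean zero and mean square at most $|c_\ell|^2$. Put $H=\sum_{\ell\in\mathcal{Q}}g_\ell$, and let $T\geq M^2$. Then the number of rough $n\leq T$ with $|H(n)|\geq V/2$ is
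$$\ll T\LL^{-1}e^{-V/20}.$$
\end{lemma}

\begin{proof}
Write $\mathbb{E}$ for the average over the group $\Gamma=\prod_{\ell\in\mathcal{Q}}(\mathbb{Z}/\ell\mathbb{Z})^*$, on which the $g_\ell$ are independent. Since $e^u\leq1+u+u^2$ for $|u|\leq1$, we have $\mathbb{E}\,e^{\pm H/4}\leq e^{V/16}$. Take $j=\lfloor V/16\rfloor$. Then
$$\mathbb{E}\,H^{2j}\leq4^{2j}(2j)!\;\mathbb{E}\cosh(H/4)\leq4^{2j}(2j)!\,e^{V/16}.$$

Expand $H^j=\sum_\psi\alpha_\psi\psi$ in the characters of $\Gamma$. Each $\psi$ that occurs is nontrivial on at most $j$ factors of $\Gamma$. It therefore corresponds to a primitive character of conductor at most $w^j$, and $w^j\leq M^{1/2}$ because $j\ll\log\LL$. For these conductors, the logarithm in (\ref{ls}) is at least $\eta\LL/2$. Rough integers are coprime to every $\ell\in\mathcal{Q}$, so the dual form of (\ref{ls}) and Parseval's identity give
$$\sum_{\substack{n\leq T\\ n\text{ rough}}}H(n)^{2j}\ll\frac{T}{\LL}\sum_\psi|\alpha_\psi|^2=\frac{T}{\LL}\,\mathbb{E}\,H^{2j}.$$
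Dividing by $(V/2)^{2j}$ and using Stirling's formula, we find that the number of $n$ in question is
$$\ll\frac{T}{\LL}\Big(\frac8V\Big)^{2j}(2j)!\,e^{V/16}\ll\frac{T}{\LL}\,V^{1/2}e^{-V/8+V/16}\ll\frac{T}{\LL}\,e^{-V/20}.\qedhere$$
\end{proof}

We measure the bias of an integer $n$ by
$$W(n)=\sum_{\ell\in\mathcal{Q}}\operatorname{Re}\big(\overline{c_\ell}\,\chi_\ell(n)\big),$$
and we apply Lemma \ref{deviation} twice.

First, take
$$g_\ell(x)=\operatorname{Re}\big(\overline{c_\ell}\,\chi_\ell(f(x))\big)-|c_\ell|^2.$$
This has mean zero by the definition of $c_\ell$. Its mean square is at most $|c_\ell|^2$, and $|g_\ell|\leq2|c_\ell|\leq1$. Here $H(x)=W(f(x))-V$. The primes in $\mathcal{E}'$ are rough, so
\begin{equation}\label{first}
\#\{p\in\mathcal{E}':W(f(p))\leq V/2\}\ll X\LL^{-1}e^{-V/20}.
\end{equation}

Secondly, for each $s\leq Y$, take $g_\ell(n)=\operatorname{Re}(\overline{c_\ell}\,\chi_\ell(sn))$, so that $H(n)=W(sn)$. Let $\mathcal{B}_s$ be the set of rough $b\leq X\LL^{k\gamma}/s$ with $W(sb)>V/2$, and let $\mathcal{B}$ be the union of the $\mathcal{B}_s$. Then
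$$\#\mathcal{B}\ll\sum_{s\leq Y}\frac{X\LL^{k\gamma}}{s\LL}\,e^{-V/20}\ll X\LL^{k\gamma-1}e^{-V/20}\log\LL.$$

Now suppose that $p\in\mathcal{E}'$ and $W(f(p))>V/2$. In (\ref{shape}), the prime $q$ exceeds $w$, so $\chi_\ell(q^k)=1$ for all $\ell\in\mathcal{Q}$. Hence $W(sb)=W(f(p))>V/2$, and $b\in\mathcal{B}$. The elements of $\mathcal{B}$ are rough and less than $X^2$, so they have at most $2/\eta$ prime factors. Proposition \ref{tool}, with $m=s$, shows that the number of such $p$ is $O(\#\mathcal{B}+X^{1-\eta/2})$.

By Lemma \ref{bias}, we have $e^{-V/20}\leq\LL^{-\delta}$ with $\delta=1/(60\varphi(dk))$. We choose $\gamma=\delta/(d+1)$. Adding in (\ref{first}), we obtain
$$\#\mathcal{E}'\ll X\LL^{k\gamma-1-\delta}\log\LL\ll X\LL^{-1-\gamma}.$$
Lemma \ref{large} now gives Theorem \ref{main} for even $d$, with $c=\gamma$.

\section{Some open problems}

We close with three questions that our method does not answer.

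\begin{problem}
Determine all the integers that are not the sum of the cube of a prime and a square-free number. Our argument for $d=3$ uses $M=X^{1/1920}$, so an explicit version of it would begin far beyond the reach of computation.
\end{problem}

\begin{problem}
Replace $p^d$ by $g(p)$, where $g$ is any fixed integer polynomial of degree $d$ with positive leading coefficient. The proof of Lemma \ref{fibre} makes little use of the shape of $f$, but both of our estimates for $\#\mathcal{E}'$ depend on it.
\end{problem}

\begin{problem}
Prove that every large integer $N\not\equiv1\pmod4$ is the sum of the fourth power of a prime and a square-free number. The cofactor $a$ may then be as large as $X^2$, and it need not have a divisor that is shared with other solutions.
\end{problem}

\begin{thebibliography}{99}

\bibitem{bombieri} E. Bombieri, \emph{Le grand crible dans la th\'eorie analytique des nombres}, Ast\'erisque 18 (1974).

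\bibitem{bp} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989), 337--357.

\bibitem{browning} T. D. Browning, Power-free values of polynomials, \emph{Arch. Math.} 96 (2011), 139--150.

\bibitem{bs} T. D. Browning and I. E. Shparlinski, Square-free values of random polynomials, arXiv:2305.15493.

\bibitem{chm} L. Caporaso, J. Harris and B. Mazur, Uniformity of rational points, \emph{J. Amer. Math. Soc.} 10 (1997), 1--35.

\bibitem{dudek} A. W. Dudek, On the sum of a prime and a square-free number, \emph{Ramanujan J.} 42 (2017), 233--240.

\bibitem{dudekplatt} A. W. Dudek and D. J. Platt, On the sum of the square of a prime and a square-free number, \emph{LMS J. Comput. Math.} 19 (2016), 16--24.

\bibitem{erdos35} P. Erd\H{o}s, The representation of an integer as the sum of the square of a prime and of a square-free integer, \emph{J. London Math. Soc.} 10 (1935), 243--245.

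\bibitem{erdos53} P. Erd\H{o}s, Arithmetical properties of polynomials, \emph{J. London Math. Soc.} 28 (1953), 416--425.

\bibitem{estermann} T. Estermann, On the representations of a number as the sum of a prime and a quadratfrei number, \emph{J. London Math. Soc.} 6 (1931), 219--221.

\bibitem{hr} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.

\bibitem{hb02} D. R. Heath-Brown, The density of rational points on curves and surfaces, \emph{Ann. of Math.} 155 (2002), 553--595.

\bibitem{hb13} D. R. Heath-Brown, Power-free values of polynomials, \emph{Q. J. Math.} 64 (2013), 177--188.

\bibitem{helfgott} H. A. Helfgott, Square-free values of $f(p)$, $f$ cubic, \emph{Acta Math.} 213 (2014), 107--135.

\bibitem{hooley67} C. Hooley, On the power free values of polynomials, \emph{Mathematika} 14 (1967), 21--26.

\bibitem{hooley77} C. Hooley, On power-free numbers and polynomials II, \emph{J. Reine Angew. Math.} 295 (1977), 1--21.

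\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.

\bibitem{nair} M. Nair, Power free values of polynomials II, \emph{Proc. London Math. Soc.} (3) 38 (1979), 353--368.

\bibitem{openai} OpenAI, Squarefree values of quartics and power-free values of polynomials, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{rao} K. Sambasiva Rao, On the representation of a number as the sum of the $k$th power of a prime and an $l$th power-free integer, \emph{Proc. Indian Acad. Sci. Sect. A} 11 (1940), 429--436.

\bibitem{reuss} T. Reuss, Power-free values of polynomials, \emph{Bull. London Math. Soc.} 47 (2015), 270--284.

\bibitem{salberger} P. Salberger, Counting rational points on projective varieties, \emph{Proc. London Math. Soc.} (3) 126 (2023), 1092--1133.

\end{thebibliography}

\end{document}
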